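# Polylogarithmically many X-ray views suffice for total-variation reconstruction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove recovery guarantees for total-variation (TV) reconstruction from few parallel-beam X-ray views. If the edges of an $n\times n$ image lie on $N$ monotone paths, TV minimization recovers it exactly and stably from $O(N^2\log^4 n)$ random views of at most $4n$ rays each. The measurement matrix is the standard sparse, nonnegative ray–pixel matrix. It follows that the nonsmooth method of Charisopoulos and Willett for nonlinear CT converges linearly with this matrix, using $O(n\log^4 n)$ rays for $n^2$ unknowns when $N$ is fixed. We also treat unpixelated objects that are piecewise constant with smooth edges. For these, $O(\log^2 n)$ uniformly random views with detector width $1/n$ give $L^1$ error $O(1/n)$. This remains true in an arbitrarily narrow angular range, or when every ray through a convex piece of metal is lost.

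## 1. The problem and previous results

Since the experiments of Candès, Romberg and Tao [5] and Sidky, Kao and Pan [20], TV minimization has been observed to recover piecewise constant images from very few projections. Classical sampling theory asks for about $n$ views at resolution $n$ [17]. The standard theorems of compressed sensing do not explain the saving, because line integrals are sparse, nonnegative and strongly dependent [14].

The best previous results fall into three groups.

**The Radon transform.** Alberti, Felisi, Santacesaria and Trapasso [1] prove that $k\gtrsim s$ random angles, up to logarithms, recover a signal that is $s$-sparse in a wavelet basis. For cartoon-like images they obtain $L^2$ error $k^{-1/4}$, up to logarithms. A typical edge of length comparable to $n$ already gives $s\gtrsim n$, so for such images this does not improve on $n$ views. Their detector is continuous, and they list detector sampling and nonlinear models as open problems.

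**Nonlinear CT.** Fridovich-Keil et al. [10] and Charisopoulos and Willett [6] replace rays by Gaussian vectors. The first open question in [6] asks for guarantees with real CT measurements, for example with random illumination angles. Lou et al. [16] improve the Gaussian bounds. They also allow nonnegative matrices under a restricted eigenvalue assumption, which requires at least $n^2$ rays whenever the constraint set has interior, as a TV ball does. Chen and Pananjady [7] study polychromatic models with unstructured measurement vectors.

**Total variation.** The guarantees of Needell and Ward [18] require a restricted isometry property. Deniţiu et al. [9] show that it fails at useful orders for the tomographic matrices they study. Block-sampling theory [2] gives support-dependent bounds for other measurements, such as parallel Fourier lines. Continuum TV theory either assumes a source condition [3, 8] or verifies one for axis-aligned images and low-pass Fourier data [13].

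To my knowledge, no earlier theorem proves that TV minimization recovers a phantom such as Shepp–Logan exactly from $o(n^2)$ X-ray line integrals. Theorem 1 does so with a number of rays that is optimal up to logarithms. Corollary 2 gives the guarantee for random illumination angles asked for in [6]. Theorem 3 shows that polylogarithmically many views also suffice without a pixel model.

## 2. Results

### 2.1 Digital images

Let $n\ge2$. An image $x\in\mathbb R^{n\times n}$ is extended by zero to $\mathbb Z^2$. It represents the function $u_x$ equal to $x(i,j)$ on $(i-1,i)\times(j-1,j)$. Its gradient
$$\nabla x(i,j)=\big(x(i+1,j)-x(i,j),\;x(i,j+1)-x(i,j)\big)$$
is supported in $G=\{0,\dots,n\}^2$. For $S\subset G$, put $S^c=G\setminus S$ and
$$\mathrm{TV}_S(x)=\sum_{p\in S}|\nabla x(p)|,\qquad \mathrm{TV}=\mathrm{TV}_G .$$
The norm on $\mathbb R^2$ may be $\ell^2$ (isotropic TV) or $\ell^1$ (anisotropic TV).

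Write $\theta=\theta(\varphi)=(\cos\varphi,\sin\varphi)$. Let $\mathcal R_\varphi u(s)$ be the integral of $u$ over the line $p\cdot\theta=s$. A *view* $(\varphi,\tau)$ records $\mathcal R_\varphi u_x(\tau+j/2)$ for $j\in\mathbb Z$. At most $4n$ of these rays meet the image square. Given $k$ views, let $A$ be the matrix whose entries are the lengths of the intersections of these rays with the pixels.

A subset of $\mathbb Z^2$ is an *increasing chain* if $(p_1-q_1)(p_2-q_2)\ge0$ for all its points $p,q$. It is a *decreasing chain* if this product is always $\le0$. Let $S\subset G$ be a union of $N\ge1$ chains, each having at most $\ell$ points in any row or column. One can always take $\ell=n+1$.

The views are independent. In each, $\tau$ is uniform on $[0,\frac12)$ and independent of $\varphi$. The angle $\varphi\in(-\frac\pi2,\frac\pi2)$ has one of two densities $w$, with an associated parameter $\Lambda$:

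- **Axis-weighted:** $w(\varphi)\propto\min\{n+1,\,1/|\sin2\varphi|\}$, and $\Lambda=\log^2n$.
- **Uniform:** $w=1/\pi$, and $\Lambda=\ell$.

Neither density depends on the image.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Fix an image $x$, a set $S$ as above, and $0<\delta\le\frac12$. Suppose*
$$k\ge C N^2\Lambda\,\log n\,\log(n/\delta).$$
*Then with probability at least $1-\delta$, every image $z$ satisfies*
$$\|z-x\|_2\le C\log n\,\big[\mathrm{TV}(z)-\mathrm{TV}(x)+2\,\mathrm{TV}_{S^c}(x)\big]_+
+CN\Lambda\log^2 n\;\frac{\|A(z-x)\|_1}{k}. \tag{1}$$
*In particular, if $\nabla x$ is supported in $S$, then $x$ is the unique minimizer of $\mathrm{TV}(z)$ subject to $Az=Ax$.*

The edges may be rough, may cross, and may lie one pixel apart. The contrasts and their signs are arbitrary.

**Example.** Take a function supported in the square and locally constant off $K$ monotone arcs, and sample it at pixel centres. Then its gradient support is covered by $4K$ chains.

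Indeed, fix an increasing arc and consider the sites $(i,j)$ whose horizontal centre-to-centre segment meets it. Two such sites with $j<j'$ satisfy $i\le i'+1$. Splitting by the parity of $i$ therefore gives two chains. Vertical segments give two more, and decreasing arcs are symmetric.

The Shepp–Logan phantom consists of ten ellipses, so $N\le160$ at every resolution. Nonvanishing curvature gives $\ell=O(\sqrt n)$. With probability $1-1/n$, it is recovered exactly from $O(\log^4n)$ axis-weighted views or from $O(\sqrt n\log^2n)$ uniform views.

**Optimality.** For $2\le N\le n$, the images supported in the first $N-1$ rows form a space of dimension $(N-1)n$. Their gradients lie on $N$ chains. If $k<(N-1)/4$, then $A$ has a kernel on this space, so no method recovers a Gaussian random element of it. Thus, for fixed $N$, the axis-weighted design uses the optimal number of rays up to a factor $O(\log^4n)$.

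### 2.2 Nonlinear measurements

Let $a_i$ be the rows of $A$. The single-material polychromatic Beer–Lambert model is
$$y_i=\psi(\langle a_i,x\rangle)+\xi_i,\qquad \psi(t)=\sum_j\nu_je^{-\mu_jt},$$
where the sum is finite, $\nu_j,\mu_j>0$ and $\sum\nu_j=1$. The model of [6] corresponds to $\psi(t)=e^{-t}$. As in [6], we minimize
$$F(z)=\frac1k\sum_i|\psi(\langle a_i,z\rangle)-y_i|$$
under a TV constraint.

Let $X$ be a closed convex set containing $x$. Assume that each $z\in X$ has $\mathrm{TV}(z)\le\mathrm{TV}(x)$ and has all its line integrals in $[0,T]$. Put
$$\gamma=|\psi'(T)|,\qquad \kappa=|\psi'(0)|/\gamma,\qquad c_*=(CN\Lambda\log^2n)^{-1},\qquad \rho=c_*/(5n).$$

**Corollary 2.** *Suppose $\nabla x$ is supported in $S$ and (1) holds.*

*(a) Every minimizer $\hat x$ of $F$ on $X$ satisfies $\|\hat x-x\|_2\le 2\|\xi\|_1/(k\gamma c_*)$. If $I_0y_i$ is Poisson with mean $I_0\psi(\langle a_i,x\rangle)$, the expected root-mean-square pixel error is at most $8/(\gamma c_*\sqrt{I_0})$.*

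*(b) Let $\xi=0$. From any $z\in X\setminus\{x\}$, the projected Polyak step*
$$z^+=\operatorname{proj}_X\Big(z-\frac{F(z)}{\kappa\|v\|_2^2}\,v\Big),\qquad
v=\frac1k\sum_i\operatorname{sign}\big(\psi(\langle a_i,z\rangle)-y_i\big)\,\psi'(\langle a_i,z\rangle)\,a_i,$$
*satisfies $\|z^+-x\|_2^2\le(1-\rho^2\kappa^{-4})\|z-x\|_2^2$.*

*(c) Let $\xi=0$, $z_0\in X$, $r_0\ge\|z_0-x\|_2$ and $r_t=r_0(1-\rho^2)^{t/2}$. The iteration*
$$z_{t+1}=\operatorname{proj}_X\Big(z_t-\frac{\rho\, r_t}{5nk}\sum_i\operatorname{sign}\big(y_i-\psi(\langle a_i,z_t\rangle)\big)a_i\Big)$$
*satisfies $\|z_t-x\|_2\le r_t$. Its rate does not depend on the attenuation $T$.*

### 2.3 Unpixelated objects, limited angles and metal

Let $D$ be the open unit disc. Let $M\subset D$ be a known set that is either empty or compact and convex with nonempty interior. It may contain arbitrary, even opaque, material. Put $\Omega=D\setminus M$.

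Let $I$ be an open interval of angles of length at most $\pi$. We assume:

> **(V)** Every point of $\Omega$ lies on a line that has normal angle in $I$ and misses $M$.

This holds for every $I$ if $M$ is empty, and for every $M$ if $|I|=\pi$.

Let $\Gamma\subset\Omega$ be a nonempty finite union of disjoint simple closed $C^4$ curves. Let $f:\Omega\to[0,1]$ be locally constant off $\Gamma$. In this setting $\mathrm{TV}(g)=|Dg|(\Omega)$.

Draw $\varphi_1,\dots,\varphi_k$ independently and uniformly from $I$. The detector cells of view $i$ are the strips $\{j/n\le p\cdot\theta(\varphi_i)<(j+1)/n\}$ that meet $D$. A strip is *usable* if it misses $M$. Define the data misfit
$$\mathfrak m(h)=\frac1k\sum_{i=1}^k\ \sum_{J\text{ usable in view }i}\Big|\int_{J\cap\Omega}h\,\Big|.$$

**Theorem 3.** *There is $C=C(f,\Gamma,I,M)$ with the following property. Let $n\ge2$, $0<\delta\le\frac12$ and $k\ge C\log n\log(n/\delta)$. With probability at least $1-\delta$, every $g\in BV(\Omega)$ with $0\le g\le1$ satisfies*
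$$\|g-f\|_{L^1(\Omega)}^2\le C\Big([\mathrm{TV}(g)-\mathrm{TV}(f)]_++\mathfrak m(g-f)+n^{-2}\Big). \tag{2}$$

Thus TV minimization subject to the data and $0\le g\le 1$ has error $O(1/n)$. With a fine enough detector, $k$ views give $L^1$ and $L^2$ error $O(e^{-c\sqrt k})$. The rate in [1], for a wider class of images, is $k^{-1/4}$.

The estimate includes edges tangent to no measured line, which are invisible in the sense of microlocal analysis [19]. This is consistent with the severe instability of limited-data tomography on Sobolev balls, since (2) is an estimate at one piecewise constant object.

Theorem 3 also covers nonlinear data $y_J=\psi(n\int_Jf)+\xi_J$ on the usable strips. Suppose $\mathrm{TV}(g)\le \mathrm{TV}(f)$ and the $\ell^1$ loss of $g$ is at most that of $f$. The arguments of $\psi$ lie in $[0,2]$, so
$$\mathfrak m(g-f)\le \frac{2\|\xi\|_1}{nk\,|\psi'(2)|}.$$
For Poisson data the expected $L^1$ error is therefore $O(n^{-1}+I_0^{-1/4})$, whatever the density of the metal.

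Both proofs use Gross's golfing scheme [12], in the inexact-certificate form of Candès and Plan [4]. The weighted density is in the spirit of Krahmer and Ward [15]. The main new step in each proof is to build the certificate from rays that cross the edges transversally.

## 3. Proof of Theorem 1

In this section $c,C$ are absolute constants. For a field $v:G\to\mathbb R^2$, the norm $\|v\|_\infty$ is its largest entry in absolute value.

### 3.1 Inversion from either half of the angles

Let $I_+=(0,\frac\pi2)$ and $I_-=(-\frac\pi2,0)$. For an image $h$, put
$$\Delta_\varphi h(s)=\mathcal R_\varphi u_h(s+\tfrac12)-\mathcal R_\varphi u_h(s).$$

**Lemma 4.** *There are real kernels $K_1,K_2$ with $|K_a(\varphi,s)|\le C/(1+s^2)$ such that, for each sign $\sigma$, every image $h$, every $p\in G$ and $a\in\{1,2\}$,*
$$\nabla_ah(p)=\int_{I_\sigma}\int_{\mathbb R}K_a(\varphi,s-p\cdot\theta)\,\Delta_\varphi h(s)\,ds\,d\varphi .$$

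*Proof.* Swapping coordinates preserves each of the two families of line directions, so it suffices to treat $a=1$. We use the convention $\hat u(\xi)=\int u(p)e^{-i\xi\cdot p}dp$. Define
$$\Phi(\xi)=\sum_q\nabla_1h(q)e^{-i\xi\cdot q},\qquad B(t)=\int_0^1e^{itr}\,dr .$$
The function $\Phi$ is $2\pi$-periodic in each variable, and $B$ has no zero in $(-2\pi,2\pi)$.

Let $E_1(i,j)=\{i\}\times[j-1,j]$ and $E_2(i,j)=[i-1,i]\times\{j\}$. As distributions,
$$\partial_au_h=\sum_q\nabla_ah(q)\cdot(\text{length measure on }E_a(q)). \tag{3}$$
Hence $i\xi_1\hat u_h(\xi)=\Phi(\xi)B(\xi_2)$. The Fourier slice theorem gives $\widehat{\Delta_\varphi h}(\lambda)=\frac{i\lambda}2B(\lambda/2)\,\hat u_h(\lambda\theta)$. Therefore, wherever the denominator is nonzero,
$$\Phi(\lambda\theta)=\frac{2\cos\varphi}{B(\lambda/2)\,B(\lambda\sin\varphi)}\;\widehat{\Delta_\varphi h}(\lambda). \tag{4}$$

Let $\alpha$ be the indicator of $[-\pi,\pi]$ convolved with a smooth even probability density supported in $(-\frac\pi4,\frac\pi4)$. Let $\beta(t)=\alpha(t-\frac{7\pi}4)$. Then $\operatorname{supp}\alpha\subset(-\frac{5\pi}4,\frac{5\pi}4)$ and $\operatorname{supp}\beta\subset(\frac\pi2,3\pi)$. The $2\pi$-translates of each function sum to $1$. Set
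$$\chi(\xi)=\beta(|\xi_1|)\,\alpha(\xi_2).$$

The $2\pi\mathbb Z^2$-translates of $\chi(\xi)\mathbf 1\{\sigma\xi_1\xi_2>0\}$ sum to $1$ almost everywhere. Indeed, once the second coordinate is fixed, the indicator selects one sign of the first coordinate, and the factors $\beta$ sum to $1$. The factors $\alpha$ then sum to $1$.

Fourier inversion on the torus, followed by polar coordinates, now gives
$$\nabla_1h(p)=\frac1{4\pi^2}\int_{\sigma\xi_1\xi_2>0}\chi\,\Phi\, e^{i\xi\cdot p}\,d\xi
=\int_{I_\sigma}\int_{\mathbb R}m_\varphi(\lambda)\,\widehat{\Delta_\varphi h}(\lambda)\,e^{i\lambda p\cdot\theta}\,d\lambda\,d\varphi,$$
where, by (4),
$$m_\varphi(\lambda)=\frac{|\lambda|\cos\varphi\;\chi(\lambda\theta)}{2\pi^2\,B(\lambda/2)\,B(\lambda\sin\varphi)}.$$

On the support of $\chi(\lambda\theta)$ we have $\frac\pi2\le|\lambda|\le\frac{13\pi}4$ and $|\lambda\sin\varphi|\le\frac{5\pi}4$. The denominator is bounded away from zero there. So $m_\varphi$ is smooth, with support and first two derivatives bounded uniformly in $\varphi$.

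Take $K_1(\varphi,s)=\int m_\varphi(\lambda)e^{-i\lambda s}d\lambda$. It is real because $m_\varphi(-\lambda)=\overline{m_\varphi(\lambda)}$. Two integrations by parts give the decay. ∎

### 3.2 One batch of views

Lemma 4 lets us assign to each chain the half of the directions that cross it. Make the chains disjoint. Let $S_+$ be the union of the increasing ones and $S_-$ the union of the rest. We may assume $\ell\le n+1$. Put
$$W(\varphi)=\min\{\ell,\,1/|\sin2\varphi|\}.$$

If $p,q$ lie on one chain of $S_\sigma$ and $\varphi\in I_\sigma$, then
$$|(p-q)\cdot\theta|=|p_1-q_1||\cos\varphi|+|p_2-q_2||\sin\varphi| .$$
For $p\neq q$ this is at least $|\sin2\varphi|/2$. Also, points of the chain that project into one unit interval lie in two adjacent rows or two adjacent columns, because $\max(|\cos\varphi|,|\sin\varphi|)>\frac12$. So at most $3W(\varphi)$ points of the chain project into any unit interval. Consequently
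$$\sum_{p\in S_\sigma}\frac1{1+(s-p\cdot\theta)^2}\le CN\,W(\varphi)\qquad(\varphi\in I_\sigma,\ s\in\mathbb R). \tag{5}$$

For the axis-weighted density, $W/w\le C\log n$. For the uniform density, $W\le\ell$ and $\int W^2\le C\ell$. In both cases
$$\sup_\varphi W/w\le C\Lambda,\qquad \mathbb E\,(W/w)^2\le C\Lambda. \tag{6}$$

**Lemma 5.** *Fix a field $v$ supported in $S$. Let $A'$ be the matrix of $b$ independent views. With probability at least $1-4(n+1)^2e^{-cb/(N^2\Lambda)}$, there is a field $r$ with $\|r\|_\infty\le\frac18\|v\|_\infty$ such that*
$$|\langle v+r,\nabla h\rangle|\le\frac{CN\Lambda}b\,\|v\|_\infty\,\|A'h\|_1\qquad\text{for every image }h .$$

*Proof.* By scaling, assume $\|v\|_\infty=1$. Consider one view $(\varphi,\tau)$ with $\varphi\in I_\sigma$. Put $s_j=\tau+j/2$ and
$$c_j=\frac1{2w(\varphi)}\sum_{p\in S_\sigma}\sum_{a=1}^2v_a(p)\,K_a(\varphi,s_j-p\cdot\theta).$$
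By (5), $|c_j|\le CNW/w$. Define a field $Z$ on $G$ by
$$Z_a(q)=\theta_a\sum_jc_j\operatorname{length}\big(E_a(q)\cap\{p: s_j\le p\cdot\theta<s_{j+1}\}\big).$$
Each edge has length one, so $\|Z\|_\infty\le CNW/w$.

Integrate the identity $(\mathcal R_\varphi u_h)'=\mathcal R_\varphi(\theta\cdot Du_h)$ from $s_j$ to $s_{j+1}$ and use (3). This gives
$$\langle Z,\nabla h\rangle=\sum_jc_j\,\Delta_\varphi h(s_j). \tag{7}$$
Averaging over $\tau$ turns $\frac12\sum_j$ into $\int ds$, and averaging over $\varphi$ cancels the factor $1/w$. Lemma 4 therefore gives
$$\langle\mathbb EZ,\nabla h\rangle=\langle v,\nabla h\rangle\qquad\text{for every image }h.$$

Let $\bar Z$ be the average of $Z$ over the $b$ views, and put $r=\bar Z-\mathbb EZ$. Then $\langle v+r,\nabla h\rangle=\langle\bar Z,\nabla h\rangle$. By (6) and (7), this is at most $CN\Lambda\|A'h\|_1/b$ in absolute value.

By (6), each entry of $Z$ is bounded by $CN\Lambda$ and has variance at most $CN^2\Lambda$. Bernstein's inequality and a union bound over the $2(n+1)^2$ entries give $\|r\|_\infty\le\frac18$ with the stated probability. ∎

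**Remark (fixed detectors).** The random offset is unnecessary if the ray spacing is $\varepsilon\le c/(N\log n)$. In that case take $s_j=j\varepsilon$ and $c_j=c(s_j)$, where
$$c(s)=\frac1{w(\varphi)}\sum_{p\in S_\sigma}\sum_av_a(p)\int_{s-1/2}^sK_a(\varphi,t-p\cdot\theta)\,dt .$$
By (5), $|c|+|c'|\le CNW/w$. Define $Z^\circ_a(q)=\theta_a\int_{E_a(q)}c(p\cdot\theta)\,dp$. Lemma 4 gives $\langle\mathbb EZ^\circ,\nabla h\rangle=\langle v,\nabla h\rangle$. Moreover $\|\mathbb EZ-\mathbb EZ^\circ\|_\infty\le C\varepsilon N\int W\le\frac1{16}$. So Lemma 5 holds with $r=\bar Z-\mathbb EZ^\circ$, and the rest of the proof of Theorem 1 is unchanged.

### 3.3 Iteration

Let $J=\lceil\log_2n\rceil$ and $H=3J+1$. Let $R$ be the least integer with $8^R\ge64nH$, so $R\le C\log n$. Form $R$ disjoint batches of $b=\lfloor k/R\rfloor$ views. With the constant of Lemma 5, put
$$\mathcal E(h)=\frac{CN\Lambda}b\|Ah\|_1+4n\,8^{-R}\|h\|_2 .$$
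Call a field $v$ *good* if
$$|\langle v,\nabla h\rangle|\le\tfrac14\mathrm{TV}_{S^c}(h)+\mathcal E(h)\qquad\text{for every image }h. \tag{8}$$

**Lemma 6.** *A fixed field $v$ supported in $S$ with $\|v\|_\infty\le1$ is good with probability at least $1-\delta/9$.*

*Proof.* Put $v^0=v$. Conditionally on the earlier batches, apply Lemma 5 to $v^{t-1}$ and batch $t$. Call the resulting field $r^t$, and set $v^t=-\mathbf 1_Sr^t$.

By the assumption on $k$, all $R$ steps succeed with probability at least $1-\delta/9$. Then $\|r^t\|_\infty\le8^{-t}$, and
$$v=\sum_{t=1}^R(v^{t-1}+r^t)+v^R-\mathbf 1_{S^c}\sum_{t=1}^Rr^t .$$
Pair this identity with $\nabla h$. The first term contributes at most $CN\Lambda\|Ah\|_1/b$. The second contributes at most $8^{-R}\cdot4\|h\|_1\le4n\,8^{-R}\|h\|_2$. The third contributes at most $\frac{\sqrt2}7\mathrm{TV}_{S^c}(h)\le\frac14\mathrm{TV}_{S^c}(h)$. ∎

### 3.4 The gradient off $S$

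For $p\in S$, let $v^*(p)$ be a subgradient of the norm $|\cdot|$ at $\nabla x(p)$. Put $v^*=0$ off $S$. Then $\|v^*\|_\infty\le1$. With $h=z-x$, convexity on $S$ and the triangle inequality on $S^c$ give
$$\mathrm{TV}(z)\ge\mathrm{TV}_S(x)+\langle v^*,\nabla h\rangle+\mathrm{TV}_{S^c}(h)-\mathrm{TV}_{S^c}(x).$$
Write $Q=[\mathrm{TV}(z)-\mathrm{TV}(x)+2\mathrm{TV}_{S^c}(x)]_+$. If $v^*$ is good, then
$$\mathrm{TV}_{S^c}(h)\le\tfrac43\big(Q+\mathcal E(h)\big). \tag{9}$$

### 3.5 The image error

As in [18], we pass from gradients to images through the Haar system. Let $\mathcal H$ be the orthonormal Haar basis on $\{1,\dots,2^J\}^2$. It contains the constant $2^{-J}$. For each dyadic square of side $L\ge2$, it also contains three functions with values $\pm1/L$ on that square. Each of these three has zero sum along every row or along every column.

For each $\phi\in\mathcal H$, summation by parts gives a field $U_\phi$ with
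$$\langle\phi,h\rangle=\langle U_\phi,\nabla h\rangle\qquad\text{for every image } h.$$
Its nonzero component is minus the partial sum of $\phi$ along the appropriate rows or columns. It is supported in the square of $\phi$, and $\|U_\phi\|_\infty\le1$. For the constant function we use that $h$ vanishes outside the full square.

For signs $\epsilon\in\{\pm1\}^{\mathcal H}$, put $U^\epsilon=\sum_\phi\epsilon_\phi U_\phi$. Each site lies in at most $J$ of the dyadic squares, so $\|U^\epsilon\|_\infty\le H$. Let $v^\epsilon=\mathbf 1_SU^\epsilon/H$.

By Lemma 6, the expected fraction of sign vectors for which $v^\epsilon$ is not good is at most $\delta/9$. By Markov's inequality, this fraction exceeds $\frac18$ with probability at most $8\delta/9$. So, with probability at least $1-\delta$, the field $v^*$ is good and $v^\epsilon$ is good for at least $\frac78$ of the sign vectors. Fix views with this property.

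Let $h=z-x$ be arbitrary. For uniform random signs, $Y=\sum_\phi\epsilon_\phi\langle\phi,h\rangle$ satisfies $\mathbb EY^2=\|h\|_2^2$ and $\mathbb EY^4\le3\|h\|_2^4$. The Paley–Zygmund inequality gives
$$\mathbb P\big(|Y|\ge\tfrac12\|h\|_2\big)\ge\tfrac3{16}>\tfrac18.$$
Hence some $\epsilon$ has both $|Y|\ge\frac12\|h\|_2$ and $v^\epsilon$ good. For that $\epsilon$,
$$\tfrac12\|h\|_2\le|\langle U^\epsilon,\nabla h\rangle|\le H|\langle v^\epsilon,\nabla h\rangle|+\sqrt2H\,\mathrm{TV}_{S^c}(h)\le H\big(2\,\mathrm{TV}_{S^c}(h)+\mathcal E(h)\big).$$

Together with (9), this gives $\|h\|_2\le8H(Q+\mathcal E(h))$. Since $8H\cdot4n\,8^{-R}\le\frac12$, the term $\|h\|_2$ in $\mathcal E(h)$ can be absorbed on the left. Finally $H\le C\log n$ and $1/b\le C(\log n)/k$. This proves (1). ∎

## 4. Proof of Corollary 2

Let $z\in X$ and $h=z-x$. By (1),
$$\|Ah\|_1/k\ge c_*\|h\|_2 .$$
In each view a pixel meets at most three rays, each in length at most $\sqrt2$. Hence, for all real numbers $t_i$,
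$$\Big\|\frac1k\sum_it_ia_i\Big\|_2\le5n\max_i|t_i|. \tag{10}$$
On $[0,T]$ we have $\gamma\le-\psi'\le\kappa\gamma$.

**(a)** We have $\gamma\|A(\hat x-x)\|_1/k\le F(\hat x)+F(x)\le2\|\xi\|_1/k$. For Poisson data, $\mathbb E|\xi_i|\le I_0^{-1/2}$ and there are at most $4nk$ rays. The root-mean-square pixel error is $\|\hat x-x\|_2/n$.

**(b)** We follow the aiming argument of [6]. Since $\psi$ is decreasing,
$$\langle v,h\rangle=\frac1k\sum_i|\psi'(\langle a_i,z\rangle)|\,|\langle a_i,h\rangle|\ge\frac{\gamma\|Ah\|_1}k\ge\frac{F(z)}\kappa .$$
Projection onto $X$ is nonexpansive, so
$$\|z^+-x\|_2^2\le\|h\|_2^2-\frac{F(z)^2}{\kappa^2\|v\|_2^2}.$$
Now use $F(z)\ge\gamma c_*\|h\|_2$ and $\|v\|_2\le5n\kappa\gamma$, the latter from (10).

**(c)** This is Goffin's step-size rule [11]. Put $h_t=z_t-x$. The signs in the iteration equal $\operatorname{sign}\langle a_i,h_t\rangle$. Therefore
$$\|h_{t+1}\|_2^2\le\|h_t\|_2^2-2\rho^2r_t\|h_t\|_2+\rho^2r_t^2 .$$
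The right side is convex in $\|h_t\|_2$. On $[0,r_t]$ it is at most $\max\{\rho^2,1-\rho^2\}\,r_t^2=r_{t+1}^2$, since $\rho\le\frac12$. Induction finishes the proof. ∎

## 5. Proof of Theorem 3

Constants may now depend on $f,\Gamma,I,M$, but not on $n,k,\delta,g$. Put $d(p)=\operatorname{dist}(p,\Gamma)$ and $h=g-f$.

We first bound the error by finitely many linear functionals of $h$. We then approximate these functionals by backprojections from the measured views. The approximation must be very accurate on $\Gamma$, but a small fixed $C^1$ error is enough elsewhere. This is why so few views are needed.

### 5.1 Reduction to finitely many functionals

**Lemma 7.** *There are $\omega_0,\dots,\omega_m\in C_c^2(\Omega)$ and a constant $C_0$ such that every $g\in BV(\Omega)$ satisfies*
$$\int_\Omega d\,|h|\le C_0\Big([\mathrm{TV}(g)-\mathrm{TV}(f)]_++\sum_{i=0}^m\Big|\int_\Omega\omega_ih\Big|\Big).$$

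*Proof.* Let $\Omega_1,\dots,\Omega_m$ be the components of $\Omega\setminus\Gamma$. Choose $\omega_i\in C_c^\infty(\Omega_i)$ with integral $1$. Take $a>0$ so small that $\{d<4a\}$ is a tubular neighbourhood of $\Gamma$, compactly contained in $\Omega$ and disjoint from these supports.

Each set $\Omega_i'=\Omega_i\cap\{d>a\}$ is a connected Lipschitz domain. The Poincaré inequality gives
$$\int_{\Omega_i'}|h|\le C\Big(|Dh|(\Omega_i')+\Big|\int\omega_ih\Big|\Big).$$

Parametrize a normal segment on either side of $\Gamma$ by the distance $t$. For almost every segment and almost every $t<a$,
$$|h(t)|\le\frac1a\int_a^{2a}|h|+|\partial_th|\big((t,2a)\big).$$
Multiply by $t$, and integrate over $0<t<a$ and over $\Gamma$. By Fubini, the derivative at distance $t'$ receives weight at most $t'^2/2$. Since $Dh=Dg$ off $\Gamma$, the two estimates give
$$\int_\Omega d\,|h|\le C\Big(\int_\Omega d^2\,|Dg|+\sum_{i=1}^m\Big|\int\omega_ih\Big|\Big). \tag{11}$$

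Near $\Gamma$, let $\tilde d$ be the signed distance, oriented so that $f$ does not decrease across $\Gamma$ in the direction $\nabla\tilde d$. This function is $C^4$. Choose $\zeta\in C_c^\infty(-a,a)$ with $\zeta(0)=1$ and $0\le\zeta(t)\le1-t^2/4$. Put
$$z=\zeta(\tilde d)\,\nabla\tilde d,\qquad \omega_0=-\operatorname{div}z,$$
extended by zero. Since $d\le2$, we have $|z|\le1-d^2/4$ throughout $\Omega$. Integration by parts gives
$$\int\omega_0f=\mathrm{TV}(f),\qquad \int\omega_0g\le\mathrm{TV}(g)-\frac14\int d^2\,|Dg| .$$
Thus $\frac14\int d^2|Dg|\le\mathrm{TV}(g)-\mathrm{TV}(f)-\int\omega_0h$. Substitute this into (11). ∎

### 5.2 Interpolation by backprojections

Let $\mathcal L\subset I\times\mathbb R$ be the open set of pairs $(\varphi,s)$ whose line misses $M$. Let $\mathcal P=C_c^2(\mathcal L)$. For $P\in\mathcal P$ and $r\in\{1,2\}$, define
$$\|P\|_{(r)}=\sum_{j=0}^r\sup|\partial_s^jP|,\qquad \mathcal BP(p)=\frac1{|I|}\int_IP(\varphi,p\cdot\theta)\,d\varphi .$$
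We use the norm $\sup|u|+\sup|\nabla u|$ on $C^1(\bar D)$. Norms on $\Gamma$ are defined in the same way with arclength derivatives.

**Lemma 8.** *The closure $V$ of $\mathcal B\mathcal P$ in $C^1(\bar D)$ contains $C_c^1(\Omega)$.*

*Proof.* This is a dual form of the classical moment proof of the support theorem [21].

Let $\omega\in C_c^1(\Omega)$. By mollification, (V), convexity of $M$ and a partition of unity, we may assume that $\omega$ is smooth and supported in a half-plane $\{u>s_0\}$, with $M\subset\{u<s_0\}$. Here $u=\pm p\cdot\theta(\varphi_0)$ for some $\varphi_0\in I$. Let $t$ be the coordinate orthogonal to $u$.

Let $Q$ be smooth and zero on $(-\infty,s_0]$. For small $|a|$, the function $Q(u+at)$ is constant along lines with a normal angle in $I$, and it vanishes near $M$. It belongs to $V$: cut off its profile outside the range attained on $\bar D$, and average over a shrinking interval of angles.

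Taking difference quotients in $a$ at $0$ shows that $t^jQ^{(j)}(u)\in V$ for all $j$. Every smooth $q$ vanishing on $(-\infty,s_0]$ has the form $Q^{(j)}$. So $V$ contains $q(u)$ times any polynomial in $t$.

The Bernstein polynomials of $\omega$ in the variable $t\in[-1,1]$ are sums of such products, and they converge to $\omega$ in $C^1(\bar D)$. ∎

**Lemma 9.** *There are a linear map $L:C^2(\Gamma)\to\mathcal P$ and a constant $C_L$ such that*
$$\|Lv\|_{(r)}\le C_L\|v\|_{C^r(\Gamma)}\quad(r=1,2),\qquad\|\mathcal BLv-v\|_{C^1(\Gamma)}\le\tfrac14\|v\|_{C^1(\Gamma)} .$$
*All the functions $Lv$ are supported in one compact subset of $\mathcal L$.*

*Proof.* By (V) and openness of $\mathcal L$, each point of $\Gamma$ lies on a line of $\mathcal L$ that is transversal to $\Gamma$ at that point. So we can cover $\Gamma$ by finitely many open arcs $U$, each with a short closed interval $I_U\subset I$, such that for $\varphi\in I_U$:

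- the map $q\mapsto q\cdot\theta$ has nonvanishing derivative along $\bar U$;
- the lines through $\bar U$ with normal $\theta$ miss $M$.

Let $\{\chi_U\}$ be a subordinate $C^4$ partition of unity. Choose smooth $\varrho_U\ge0$, supported in $I_U$, with mean $1$ over $I$. Define
$$P_U(\varphi,q\cdot\theta)=\varrho_U(\varphi)\,\chi_U(q)\,v(q)\qquad(q\in U,\ \varphi\in I_U),$$
and let $P_U=0$ elsewhere. Then $P_U\in\mathcal P$ and $\|P_U\|_{(r)}\le C\|v\|_{C^r}$. On $U$ we have $\mathcal BP_U=\chi_Uv$ exactly.

For $p\notin\operatorname{supp}\chi_U$, change variables from $\varphi$ to the point $q\in U$ determined by $(p-q)\cdot\theta=0$. With $\mathbf t(q)$ the unit tangent, this gives
$$\mathcal BP_U(p)=\frac1{|I|}\int_U\frac{\varrho_U(\varphi_{pq})\,|\mathbf t(q)\cdot\theta(\varphi_{pq})|}{|p-q|}\,\chi_U(q)\,v(q)\,dq .$$
Here $\varphi_{pq}$ is the normal angle of the line $pq$, taken modulo $\pi$. The kernel is smooth in $p\ne q$, because $\mathbf t(q)\cdot\theta\neq0$ on the support of $\varrho_U$.

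The set $\Gamma\setminus U$ is at positive distance from $\operatorname{supp}\chi_U$. Hence the remainder
$$Kv=\sum_U\mathcal BP_U\big|_\Gamma-v$$
satisfies $\|Kv\|_{C^2(\Gamma)}\le C\sup|v|$.

It remains to remove this smooth remainder. Fix $\varepsilon>0$. Fejér means of sufficiently high order on each curve give a finite-rank operator $\Pi u=\sum_j\lambda_j(u)e_j$ with
$$\|\Pi u-u\|_{C^1}\le\varepsilon\|u\|_{C^2},\qquad|\lambda_j(u)|\le C\sup|u|.$$
Each $e_j$ extends to a function in $C_c^1(\Omega)$. By Lemma 8, choose $P_j\in\mathcal P$ with $\sum_j\|\mathcal BP_j-e_j\|_{C^1(\Gamma)}\le\varepsilon$. Set
$$Lv=\sum_UP_U-\sum_j\lambda_j(Kv)\,P_j .$$
On $\Gamma$,
$$\mathcal BLv-v=(Kv-\Pi Kv)+\sum_j\lambda_j(Kv)\,(e_j-\mathcal BP_j).$$
The $C^1$ norm of the right side is at most $C\varepsilon\sup|v|$, with $C$ independent of $\varepsilon$. Take $\varepsilon$ small. ∎

### 5.3 Sampling the angles

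Let $\widehat{\mathcal B}P$ be the average of $P(\varphi,p\cdot\theta)$ over $b$ independent uniform angles. Suppose $\|P\|_{(1)}\le A_1$, $\|P\|_{(2)}\le A_2$ and $0<e\le A_2$. Then
$$\mathbb P\big(\|\widehat{\mathcal B}P-\mathcal BP\|_{C^1(\bar D)}>e\big)\le C(A_2/e)^2\exp(-cbe^2/A_1^2). \tag{12}$$
Indeed, the summands and their first derivatives are bounded by $A_1$ and are $A_2$-Lipschitz in $p$. Apply Hoeffding's inequality on a net of spacing $ce/A_2$.

**Lemma 10.** *Fix $\omega\in C_c^2(\Omega)$ and $0<\varepsilon<1$. There are a constant $C$ and a compact set $\mathcal K\subset\mathcal L$ with the following property. If $k\ge C\log n\log(n/\delta)$, then with probability at least $1-\delta$ there are functions $q_1,\dots,q_k$ such that*
$$\|q_i\|_{C^1(\mathbb R)}\le C,\qquad \{\varphi_i\}\times\operatorname{supp}q_i\subset\mathcal K,$$
*and $\eta(p)=\frac1k\sum_iq_i(p\cdot\theta(\varphi_i))$ satisfies*
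$$|\omega-\eta|\le\varepsilon d+n^{-2}\qquad\text{on }\bar D.$$

*Proof.* Put $\varepsilon'=\varepsilon/(1+2C_L)$ and $R=\lceil2\log_2n\rceil$. Form disjoint batches of sizes
$$b_t=\Big\lfloor\frac k4\Big(2^{-t}+\frac1{R+1}\Big)\Big\rfloor,\qquad t=0,\dots,R .$$
Then $b_t\ge2^{-t}k/8$, and each $b_t$ exceeds a large constant times $\log(n/\delta)$. Let $\widehat{\mathcal B}_t$ be the empirical backprojection of batch $t$.

By Lemma 8, choose a deterministic $P_0$ with $\|\omega-\mathcal BP_0\|_{C^1(\bar D)}\le\varepsilon'/2$. By (12), with failure probability at most $\delta/(R+1)$,
$$\|\omega-\widehat{\mathcal B}_0P_0\|_{C^1(\bar D)}\le\varepsilon'.$$
Let $v_0=(\omega-\widehat{\mathcal B}_0P_0)|_\Gamma$. For $t\ge1$ define
$$P_t=Lv_{t-1},\qquad v_t=v_{t-1}-(\widehat{\mathcal B}_tP_t)|_\Gamma .$$
Lemma 9 gives the deterministic bound $\|v_t\|_{C^2}\le C^{t+1}$. For $t\le R$ this is at most a fixed power of $n$.

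We claim that $\|v_t\|_{C^1}\le\varepsilon'2^{-t}$. Assume this for $t-1$ and condition on the earlier batches. Apply (12) with
$$A_1=C_L\varepsilon'2^{1-t},\qquad e=\varepsilon'2^{-t-1}.$$
The ratio $e/A_1$ is constant, and $A_2/e$ can be taken to be a fixed power of $n$. So this step fails with probability at most $\delta/(R+1)$. When it succeeds, Lemma 9 gives
$$\|v_t\|_{C^1}\le\tfrac14\varepsilon'2^{1-t}+\varepsilon'2^{-t-1}=\varepsilon'2^{-t}.$$

Suppose all steps succeed, and let $\eta=\sum_{t=0}^R\widehat{\mathcal B}_tP_t$. On $\Gamma$ we have $|\omega-\eta|=|v_R|\le n^{-2}$. On the disc,
$$\|\omega-\eta\|_{C^1(\bar D)}\le\varepsilon'+\sum_{t\ge1}C_L\varepsilon'2^{1-t}\le\varepsilon .$$
Since $\bar D$ is convex, these two bounds give the pointwise estimate.

A view $i$ in batch $t$ has profile $q_i=(k/b_t)P_t(\varphi_i,\cdot)$. Its $C^1$ norm is at most $8\cdot2^t\cdot C2^{-t}=8C$. Unused views receive $q_i=0$. The support statement follows from Lemma 9 and the choice of $P_0$. ∎

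### 5.4 Conclusion

The left side of (2) is at most $\pi^2$. We may therefore assume that $n$ exceeds a fixed constant and that $\mathrm{TV}(g)\le\mathrm{TV}(f)+1$.

Extend $h$ by zero to $\mathbb R^2$. Since $|h|\le1$, its total variation is at most $\mathrm{TV}(g)+\mathrm{TV}(f)+\operatorname{length}(\partial\Omega)\le C$. Hence every projection $\mathcal R_\varphi h$ has total variation at most $C$.

Apply Lemma 10 to each of $\omega_0,\dots,\omega_m$, with failure probability $\delta/(m+1)$ and with $\varepsilon$ so small that $C_0(m+1)\varepsilon\le\frac12$. Consider one of the resulting functions $\eta$. Then
$$\int\eta h=\frac1k\sum_i\int q_i\,\mathcal R_{\varphi_i}h\,ds .$$

Let $\bar q_i$ be the average of $q_i$ on each detector interval. On such an interval, $q_i-\bar q_i$ has mean zero and size at most $C/n$. Its integral against $\mathcal R_{\varphi_i}h$ is therefore at most $Cn^{-2}$ times the variation of $\mathcal R_{\varphi_i}h$ on that interval. So replacing every $q_i$ by $\bar q_i$ changes $\int\eta h$ by at most $Cn^{-2}$.

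The lines in $\mathcal K$ stay a fixed distance from $M$. For large $n$, every strip on which $\bar q_i\ne0$ thus misses $M$. It follows that
$$\Big|\int\eta h\Big|\le C\big(\mathfrak m(h)+n^{-2}\big).$$

Put $Y=\int_\Omega d\,|h|$. The pointwise estimate in Lemma 10 now gives, for each $i=0,\dots,m$,
$$\Big|\int\omega_ih\Big|\le\varepsilon Y+C\big(\mathfrak m(h)+n^{-2}\big).$$
Insert these bounds in Lemma 7 and absorb $Y/2$ on the left:
$$Y\le C\Big([\mathrm{TV}(g)-\mathrm{TV}(f)]_++\mathfrak m(h)+n^{-2}\Big).$$

Finally, the set $\Omega\cap\{d<t\}$ has area at most $Ct$. So $\|h\|_{L^1}\le Ct+Y/t$ for every $t>0$. Optimizing over $t$ gives $\|h\|_{L^1}^2\le CY$, which proves (2). ∎

## 6. Scope and open questions

Both theorems concern a fixed object and random parallel-beam views. They do not cover equispaced angles. The constants are not optimized, so the theorems establish the scaling in $n$ and do not predict the exact view counts seen in experiments.

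Theorem 1 uses the exact square-pixel model, through the periodicity in Lemma 4. In general its polylogarithmic bound uses the axis-weighted density. The gap between the sufficient $N^2$ and the necessary $N$ remains open.

Theorem 3 needs no pixel model and no weighting, but it excludes corners and junctions. Its constant may be very large when $I$ is narrow or the edges are close to each other or to $M$.

The nonlinear statements assume a single material. They also assume that the TV radius is known, as in the experiments of [16].

## References

1. G. S. Alberti, A. Felisi, M. Santacesaria, S. I. Trapasso. Compressed sensing for inverse problems and the sample complexity of the sparse Radon transform. *J. Eur. Math. Soc.*, 2025. arXiv:2302.03577.
2. C. Boyer, J. Bigot, P. Weiss. Compressed sensing with structured sparsity and structured acquisition. arXiv:1505.01619.
3. M. Burger, S. Osher. Convergence rates of convex variational regularization. *Inverse Problems* 20, 2004.
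4. E. Candès, Y. Plan. A probabilistic and RIPless theory of compressed sensing. *IEEE Trans. Inf. Theory* 57, 2011.
5. E. Candès, J. Romberg, T. Tao. Robust uncertainty principles. *IEEE Trans. Inf. Theory* 52, 2006.
6. V. Charisopoulos, R. Willett. Nonlinear tomographic reconstruction via nonsmooth optimization. *SIAM J. Math. Data Sci.* 7, 2025. arXiv:2407.12984.
7. X. Chen, A. Pananjady. Signal recovery in the polychromatic computed tomography model: injectivity and complexity. arXiv:2609.23040.
8. Y. De Castro, V. Duval, R. Petit. Exact recovery of the support of piecewise constant images via total variation regularization. arXiv:2307.03709.
9. A. Deniţiu, S. Petra, Cl. Schnörr, Ch. Schnörr. Phase transitions and cosparse tomographic recovery of compound solid bodies from few projections. *Fund. Inform.* 135, 2014.
10. S. Fridovich-Keil, F. Valdivia, G. Wetzstein, B. Recht, M. Soltanolkotabi. Gradient descent provably solves nonlinear tomographic reconstruction. *IEEE Trans. Inf. Theory*, 2026.
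11. J.-L. Goffin. On convergence rates of subgradient optimization methods. *Math. Program.* 13, 1977.
12. D. Gross. Recovering low-rank matrices from few coefficients in any basis. *IEEE Trans. Inf. Theory* 57, 2011.
13. M. Holler, B. Wirth. Exact reconstruction and reconstruction from noisy data with anisotropic total variation. arXiv:2207.04757.
14. J. S. Jørgensen, E. Y. Sidky. How little data is enough? Phase-diagram analysis of sparsity-regularized X-ray CT. arXiv:1412.6833.
15. F. Krahmer, R. Ward. Stable and robust sampling strategies for compressive imaging. *IEEE Trans. Image Process.* 23, 2014.
16. M. Lou, K. A. Verchand, S. Fridovich-Keil, A. Pananjady. Accurate, provable, and fast polychromatic tomographic reconstruction: a variational inequality approach. *SIAM J. Imaging Sci.* 19, 2026.
17. F. Natterer. *The Mathematics of Computerized Tomography.* SIAM, 2001.
18. D. Needell, R. Ward. Stable image reconstruction using total variation minimization. *SIAM J. Imaging Sci.* 6, 2013.
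19. E. T. Quinto. Singularities of the X-ray transform and limited data tomography in $\mathbb R^2$ and $\mathbb R^3$. *SIAM J. Math. Anal.* 24, 1993.
20. E. Y. Sidky, C.-M. Kao, X. Pan. Accurate image reconstruction from few-views and limited-angle data in divergent-beam CT. *J. X-Ray Sci. Technol.* 14, 2006.
21. R. S. Strichartz. Radon inversion: variations on a theme. *Amer. Math. Monthly* 89, 1982.
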